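\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem*{franks}{Franks' Lemma}
\numberwithin{equation}{section}
\newcommand{\End}{\mathrm{End}^1(M)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Chain transitivity for endomorphisms]{Chain transitivity and domination for endomorphisms with critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an endomorphism of a closed manifold with a critical point either has a nontrivial dominated splitting or is a $C^1$-limit of maps with a trapping region. This extends a theorem of Lizana, Potrie, Pujals and Ranter from robustly transitive to robustly chain transitive maps. The main step is a connecting lemma for pseudo-orbits of non-invertible maps. It also shows that, for a $C^1$-generic endomorphism, chain transitivity implies transitivity and the periodic points are dense in the chain recurrent set.
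\end{abstract}

\maketitle

\section{Introduction}

In what follows $M$ is a closed Riemannian manifold of dimension $d$, and $\End$ is the space of its $C^1$ self-maps, or \emph{endomorphisms}, with the $C^1$ topology. A point is \emph{critical} if the derivative there is not invertible.

A \emph{$\delta$-chain} of $f$ is a sequence $x_0,\dots,x_n$, $n\ge1$, with $\dist(f(x_i),x_{i+1})<\delta$. We write $x\dashv y$ if there are $\delta$-chains from $x$ to $y$ for all $\delta>0$. The map is \emph{chain transitive} if $x\dashv y$ for all $x,y$, and \emph{robustly chain transitive} if this holds for all maps in a neighborhood of it. A \emph{trapping region} is an open set $U\neq\emptyset,M$ with $f(\overline U)\subset U$. By considering the points that $\delta$-chains reach from a given one, one sees that $f$ is chain transitive exactly when it has no trapping region.

Lizana, Potrie, Pujals and Ranter \cite{LPPR} proved that a map with a critical point has a dominated splitting if every nearby map has a dense orbit. We show that no assumption on true orbits is needed.

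\begin{thm}\label{A}
A robustly chain transitive endomorphism with a critical point has a nontrivial dominated splitting. Equivalently, every endomorphism with a critical point has a nontrivial dominated splitting or is a $C^1$-limit of endomorphisms with a trapping region.
\end{thm}

We use the definition of \cite{LPPR}. A \emph{nontrivial dominated splitting} consists of constants $1\le\kappa<d$, $\ell\ge1$, $\alpha>0$ and, along each full orbit $(x_i)_{i\in\mathbb Z}$, splittings $T_{x_i}M=E_i\oplus F_i$ with $\dim E_i=\kappa$ and the following properties.
\begin{description}
\item[Invariance] $Df(E_i)\subset E_{i+1}$ and $Df(F_i)=F_{i+1}$.
\item[Angle] The angle between $E_i$ and $F_i$ is at least $\alpha$.
\item[Domination] $\|Df^\ell u\|\le\frac12\|Df^\ell v\|$ for unit vectors $u\in E_i$, $v\in F_i$.
\end{description}

In the absence of domination, \cite{LPPR} gives a non-transitive perturbation. The obstruction given by Theorem~\ref{A} survives every further $C^0$-small perturbation. In particular, the theorem applies as soon as transitive maps are \emph{dense} near $f$. For connected $M$ it is enough that maps without wandering points be dense near $f$.

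The topological obstruction of \cite{LPPR} is strengthened in the same way. There, transitive maps of an even-dimensional sphere are shown to have empty interior. They are in fact nowhere dense.

\begin{corollary}\label{cor}
Suppose that $M$ is connected, $d\ge2$, and $TM$ has no subbundle of rank strictly between $0$ and $d$, as happens for even-dimensional spheres. Then the maps with a trapping region are open and dense in $\End$.
\end{corollary}

Theorem~\ref{A} rests on the following description of generic recurrence.

\begin{thm}\label{B}
There is a residual set $\mathcal R\subset\End$ such that, for $f\in\mathcal R$:
\begin{enumerate}[label=$\mathrm{(\alph*)}$]
\item if $x\dashv y$, then every neighborhood of $x$ has a forward iterate that meets any given neighborhood of $y$;
\item the periodic points are dense in $\{x:x\dashv x\}$.
\end{enumerate}
In particular, every chain transitive $f\in\mathcal R$ has a dense forward orbit.
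\end{thm}

This in turn comes from a connecting lemma. Two points lie in the same \emph{grand orbit} if their forward orbits meet. Call $f$ \emph{non-degenerate} if no periodic orbit has a multiplier of modulus one, no critical point has a finite forward orbit, and each grand orbit contains only finitely many critical points. This is a generic condition. For a local diffeomorphism it just says that the periodic orbits are hyperbolic.

\begin{thm}\label{C}
Let $f$ be non-degenerate, let $\mathcal U$ be a neighborhood of $f$, and suppose that $x\dashv y$. Given neighborhoods of $x$ and $y$, there are points $x'$ and $y'$ in them, a map $g\in\mathcal U$ and $n\ge1$ such that $g^n(x')=y'$. If $x=y$, one can take $x'=y'$.
\end{thm}

\subsection{Earlier work}
For diffeomorphisms, robust transitivity implies domination by the work of Ma\~n\'e \cite{Ma}, D\'iaz--Pujals--Ures \cite{DPU} and Bonatti--D\'iaz--Pujals \cite{BDP}. Building on Hayashi's connecting lemma \cite{Ha}, Bonatti and Crovisier \cite{BC} proved the invertible case of Theorems~\ref{B} and~\ref{C}. This led to a dichotomy for the chain recurrence classes of generic diffeomorphisms \cite{ABC}. See \cite{CP} for recent work on trapping regions and robust transitivity of partially hyperbolic diffeomorphisms.

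For non-invertible maps the critical point in Theorem~\ref{A} is needed, as conformal expanding maps show. Domination for robustly transitive maps with critical points is due to Lizana and Ranter \cite{LR} on surfaces and to \cite{LPPR} in all dimensions. The closing lemma was proved by Wen \cite{We} for local diffeomorphisms and by Rovella and Sambarino \cite{RS} for generic endomorphisms. The latter gives generic density of periodic points in the non-wandering set, which Theorem~\ref{B}(b) extends. We know of no earlier connecting lemma for pseudo-orbits of general non-invertible maps. We do not prove a version of Theorem~\ref{A} for individual chain recurrence classes.

\subsection{Comparison with previous methods}
We keep the outline of \cite{BC}: the jumps of a chain are gathered in a tower of boxes, parts of the chain are cut out, and the remaining jumps are spread over many iterates. In \cite{BC} the cuts are organized by tiles whose shape is adapted to the derivative along one orbit segment.

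When $f$ is not injective, other parts of the chain can enter the forward images of a box without passing through the box. We therefore perturb on the whole tree of preimages, as Wen does to remove a single jump. But different branches of the tree call for tiles of different shapes, and all branches share the levels near the root. This is the difficulty we have to overcome.

To obtain the splitting we use kernels and images of products of minimal rank, as in \cite{LR,LPPR}. We also use the principle that directions which are not dominated can be mixed by a perturbation \cite{Ma,BV}.

\subsection{Outline of the proof}
The heart of the paper is a linear statement, Proposition~\ref{lin}, in which a jump is an error vector to be removed. We first show that a bounded number of levels can shrink an error by a definite factor, on all branches at once (Lemma~\ref{shrink}). To do so, we push each point away from the original targets of the nearby pieces of the chain that come last in time.

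We apply this repeatedly, at scales chosen without knowing the deeper part of the branch (Lemma~\ref{weights}). The gains add up linearly, while the new errors add up only in the quadratic sense. On each branch this lets us remove a long error in one direction, up to a much smaller remainder. The other directions are handled deeper in the tree by induction on the dimension, and the remainder is removed in a single iterate.

\subsection{Organization}
In \S\ref{s2} we give a criterion for domination. In \S\ref{s3} we deduce Theorems~\ref{B} and~\ref{A} and the corollary from Theorem~\ref{C}. In \S\ref{s4} we reduce Theorem~\ref{C} to the linear statement, which is proved in \S\ref{s5}.

\section{A criterion for domination}\label{s2}

We use the following standard form of the lemma in \cite{Fr}; see also \cite{LPPR}.

\begin{franks}
Let $\mathcal U$ be a neighborhood of $f\in\End$. There are a neighborhood $\mathcal V$ of $f$ and $\eps>0$ with the following property. Let $g\in\mathcal V$, let $\Sigma\subset M$ be finite, and for $x\in\Sigma$ let $B_x:T_xM\to T_{g(x)}M$ be linear with $\|B_x-Dg_x\|<\eps$. Then some $\hat g\in\mathcal U$ satisfies $\hat g(x)=g(x)$ and $D\hat g_x=B_x$ on $\Sigma$.
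\end{franks}

Let $A_i:H_i\to H_{i+1}$, $0\le i<n$, be linear maps between $d$-dimensional Euclidean spaces. An \emph{$\eps$-product} is a map $B_{n-1}\cdots B_0$ with $\|B_i-A_i\|<\eps$ for all $i$.

\begin{lemma}\label{dom}
Suppose that $\|A_i\|\le K$ and $0<\eps\le K$. Let $F_0\subset H_0$ have dimension $k$ and let $E_n\subset H_n$ have codimension $k$. Assume that no $\eps$-product sends a nonzero vector of $F_0$ into $E_n$. Put
\[
F_i=A_{i-1}\cdots A_0F_0,\qquad E_i=(A_{n-1}\cdots A_i)^{-1}E_n,\qquad \gamma=\eps^2/(4K^2).
\]
Then $\dim F_i=k$, $H_i=E_i\oplus F_i$, and:
\begin{enumerate}[label=$\mathrm{(\roman*)}$]
\item $\dist(A_iv,E_{i+1})\ge\eps|v|$ for $v\in F_i$ and $0\le i<n$;
\item for $1\le i<j<n$ and unit vectors $e\in E_i$, $v\in F_i$,
\[
|A_{j-1}\cdots A_ie|\le\gamma^{-1}(1+\gamma)^{i-j}\,|A_{j-1}\cdots A_iv|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The unperturbed product shows that $\dim F_i=k$ and $F_i\cap E_i=0$. Since $E_i$ has codimension at most $k$, the two spaces span $H_i$.

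Let $w=B_{j-1}\cdots B_0v_0$, where $v_0\in F_0$, $j<n$ and $\|B_l-A_l\|<\eps$. Then
\begin{equation}\label{far}
\dist(A_jw,E_{j+1})\ge\eps|w|.
\end{equation}
Otherwise a rank one change of $A_j$ of norm less than $\eps$ would send $w$ into $E_{j+1}$, against the hypothesis. This gives (i). By (i), for $l\ge1$ the projection $\Pi_l$ onto $E_l$ along $F_l$ has norm at most $2K/\eps$.

For (ii), write $e'$ and $v'$ for the images of $e$ and $v$ in $H_j$. The preimage of $v$ in $F_{i-1}$ has norm at least $1/K$. So a change of $A_{i-1}$ of norm at most $\eps/2$ sends it to $v+\frac\eps{2K}e$. For $i\le l<j$ take $B_l=A_l(\mathrm{id}+\gamma\Pi_l)$, which is within $\eps/2$ of $A_l$. We arrive at
\[
w=v'+\tfrac\eps{2K}(1+\gamma)^{j-i}e'.
\]
Since $A_je'\in E_{j+1}$, \eqref{far} gives $\eps|w|\le K|v'|$. Hence $\frac\eps{2K}(1+\gamma)^{j-i}|e'|\le\frac{2K}\eps|v'|$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{s3}

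In this section we assume Theorem~\ref{C}. The first lemma is a variant of the observation in \cite{RS} that the orbits of a generic map meet the critical set at most $d$ times.

\begin{lemma}
The non-degenerate maps contain a residual subset of $\End$.
\end{lemma}

\begin{proof}
For each $n$, consider the maps that have one of the following:
\begin{itemize}
\item a periodic point of period at most $n$ with a multiplier of modulus one;
\item a critical point $c$ with $f^i(c)=f^j(c)$ for some $i<j\le n$;
\item critical points $c_0,\dots,c_d$, pairwise at least $1/n$ apart, such that the points $f^{j_i}(c_i)$ coincide for some $j_i\le n$.
\end{itemize}
They form a closed set. In the first two cases there are $s$ distinct points subject to $s$ equations $f(x_i)=x_{\sigma(i)}$ and to a semialgebraic condition of positive codimension on the derivatives. In the third there are $s$ distinct points subject to $s-1$ such equations, with $\det Df=0$ at $d+1$ of them. Each case defines a countable union of submanifolds of codimension greater than $sd$ in the space of $s$-fold $1$-jets. By the multijet transversality theorem \cite[Ch.~II, \S4]{GG}, a generic smooth map avoids them all. So these closed sets are nowhere dense.
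\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $(O_i)$ be a countable base of $M$. Let $\mathcal A_{ij}$ be the set of maps with an orbit of positive length from $O_i$ to $O_j$. Let $\mathcal B_i$ be the set of maps with a hyperbolic periodic point in $O_i$. These sets are open. Let $\mathcal R$ consist of the non-degenerate maps outside all their boundaries.

If $f\in\mathcal R$ and $x\dashv y$, with $x\in O_i$ and $y\in O_j$, then $f\in\overline{\mathcal A_{ij}}$ by Theorem~\ref{C}. Hence $f\in\mathcal A_{ij}$, which is (a). The same argument with $\mathcal B_i$ gives (b), since a periodic point can be made hyperbolic by Franks' Lemma. If $f$ is chain transitive, each $\bigcup_nf^{-n}(O_j)$ is open and dense, and Baire's theorem gives a dense orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\mathcal U$ be a neighborhood of $f$ made of chain transitive maps. Take $\mathcal V\subset\mathcal U$ and $\eps$ from Franks' Lemma. Shrink $\mathcal V$ so that, for all $g\in\mathcal V$, we have $\|Dg\|\le K$ with a fixed $K\ge\eps$, and $Dg$ is within $\eps$ of a singular map on some open set.

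Let $g\in\mathcal V\cap\mathcal R$. Its periodic points are dense, and it has a dense orbit $(z_i)_{i\ge0}$. The $z_i$ are distinct, and every tail of this orbit is dense. Let $k$ be the least rank of an $\eps$-product of $Dg$ along a segment of this orbit. Then $k<d$. Using local trivializations, such a product can be copied, with the same rank, to any sufficiently close orbit segment. So rank $k$ occurs on arbitrarily late segments. It also occurs on a segment of distinct points of a periodic orbit. If $k=0$, Franks' Lemma gives a map in $\mathcal U$ with a sink, hence with a trapping region. Thus $1\le k<d$.

Any late segment $z_a,\dots,z_b$ is preceded and followed by segments that carry rank $k$. Filling the gaps with unperturbed derivatives, we get an $\eps$-product $P_-$ ending at $z_a$ and an $\eps$-product $P_+$ starting at $z_b$, both of rank $k$. For every $\eps$-product $B$ from $z_a$ to $z_b$, the rank of $P_+BP_-$ is still $k$. So Lemma~\ref{dom} applies to this segment, with the subspaces $\operatorname{Im}P_-$ and $\ker P_+$.

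Take $g_n\to f$ in $\mathcal V\cap\mathcal R$, all with the same $k$. Every full orbit $(x_i)$ of $f$ is a pointwise limit of longer and longer late segments of the dense orbits of the $g_n$. Pass to a subsequence along which the subspaces of Lemma~\ref{dom} converge, for each $i$, to subspaces $E_i,F_i$ of $T_{x_i}M$. The inclusions $Df(E_i)\subset E_{i+1}$, $Df(F_i)\subset F_{i+1}$ and the inequalities (i) and (ii) pass to the limit. By (i), $Df(F_i)=F_{i+1}$, and the sine of the angle between $E_i$ and $F_i$ is at least $\eps/K$. By (ii), domination holds with $\ell$ depending only on $\eps$ and $K$.
\end{proof}

\subsection{Proof of Corollary \ref{cor}}
Openness is clear. If density fails, there is a robustly chain transitive map $f$, and it is onto. If $f$ has a critical point, Theorem~\ref{A} gives a dominated splitting. Its weak part is a continuous subbundle of $TM$ by \cite[\S2.1]{LPPR}. If $f$ is a covering with more than one sheet, then $\chi(M)=0$, so $M$ has a line field. If $f$ is a diffeomorphism, then by \cite{BC} the manifold is a homoclinic class of a generic nearby diffeomorphism. No small perturbation has sinks or sources, so this class has a dominated splitting by \cite{BDP}. Each case contradicts the hypothesis. Even-dimensional spheres satisfy the hypothesis by the Euler class argument in \cite[\S3.1]{LPPR}. \qed

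\section{Proof of Theorem \ref{C}}\label{s4}

\subsection{The linear model}
Fix $K\ge1$. A \emph{tree of norms} on a vector space $V$ is a finite tree with root $o$, with a Euclidean norm $|\cdot|_a$ on $V$ for each node $a$, such that
\[
|\cdot|_{a^-}\le K|\cdot|_a,
\]
where $a^-$ is the parent of $a$. We write $B_a$ for the closed unit ball of $|\cdot|_a$. The root has depth $0$, and we picture it at the top.

A \emph{family of passages} is a finite totally ordered set with a pseudo-metric $\Delta$, which may take the value $\infty$. Each passage $k$ has a \emph{scale} $\tau_k>0$, a \emph{target} $x_k\in V$, and a \emph{branch}, which is a descending path from the root. In the application, passages are the visits of a chain to a box, ordered by time. The pseudo-metric records coordinates that have been forgotten in the induction.

For $k<l$, we say that $k$ \emph{absorbs} $l$ when we delete the passages in $(k,l]$ and give $k$ the target of $l$. A \emph{pruning} is a sequence of absorptions. For a surviving passage $k$, we denote by $\hat k$ the original owner of its target. The intervals $[k,\hat k]$ partition the original family. When we prune a subfamily, we also delete the other passages lying in these intervals.

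\begin{lemma}\label{select}
Let $k\rhd l$ be a reflexive relation, defined for $k\le l$. There is a pruning such that $k\rhd\hat k$ for every survivor $k$, and $k\rhd l$ for no survivors $k<l$.
\end{lemma}

\begin{proof}
In increasing order, select $l$ unless $k\rhd l$ for some $k$ already selected. Keep the last passage if it is selected, and otherwise let such a $k$ absorb it. Repeat with the passages before the survivor just obtained.
\end{proof}

A \emph{path} for $k$ is a choice of points $p_{k,a}\in V$ at the nodes of its branch, with $p_{k,o}$ equal to its current target. Its \emph{steps} are $v_{k,a}=p_{k,a^-}-p_{k,a}$. Given $\eps>0$, two passages through $a\ne o$ are \emph{compatible at $a$} if
\begin{equation}\label{comp}
|v_{k,a}-v_{l,a}|_{a^-}\le\eps\,|p_{k,a}-p_{l,a}|_a .
\end{equation}

\begin{prop}\label{lin}
Given $m\ge0$, $K\ge1$ and $\eps\in(0,1)$, there are $N,C\ge1$ with the following property. Consider a tree of norms on an $m$-dimensional space and a family of passages whose branches reach depth at least $N$. Suppose that each passage has a \emph{source} $y_k\in V$, and that:
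\begin{enumerate}[label=$\mathrm{(\alph*)}$]
\item $|x_k-y_k|_o\le3\tau_k$;
\item if $k<l$ and $\Delta(k,l)\le C$, then $\frac12\le\tau_k/\tau_l\le2$ and $|y_k-y_l|_o>\tau_k$.
\end{enumerate}
Then there are a pruning and paths for the survivors such that:
\begin{enumerate}[label=$\mathrm{(\roman*)}$]
\item $p_{k,a}=y_k$ at depths at least $N$;
\item $\Delta(k,\hat k)\le C$ and $|v_{k,a}|_{a^-}\le C\tau_k$;
\item survivors with $\Delta(k,l)\le1$ are compatible at all their common nodes.
\end{enumerate}
\end{prop}

The constants do not depend on the number of branches, and no upper bound on $|\cdot|_a$ in terms of $|\cdot|_{a^-}$ is assumed.

\subsection{Perturbation boxes}
Let $z$ be a regular value of $f,\dots,f^N$, and let $B$ be a small coordinate ball around $z$. For $j\le N$, the set $f^{-j}(B)$ is a finite union of disjoint sheets, each mapped diffeomorphically onto $B$. These sheets are the nodes of a tree.

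Use $f^j$ to pull the coordinates of $B$ back to each sheet. Then $f$ is the identity from a sheet to its parent. Let $|\cdot|_a$ be the Riemannian norm, in these coordinates, at the preimage of $z$ in the sheet $a$. This is a tree of norms with $K=\max(1,\sup\|Df\|)$. Take $B$ so small that on each sheet $a$ the Riemannian norm stays within a factor $2$ of $|\cdot|_a$. An open set with compact closure in such a ball is a \emph{box of order $N$}.

A \emph{tower of order $N$} is a finite disjoint union $U$ of boxes of order $N$ such that $U\cap f^{-j}(U)=\emptyset$ for $1\le j\le N$.

\begin{lemma}\label{box}
Let $\mathcal U$ be a neighborhood of $f\in\End$. There is $N$ such that, for every tower $U$ of order $N$ and every compact $P\subset U$, some $\eta>0$ has the following property. Let $z_0,\dots,z_n$, $n\ge1$, be a sequence with endpoints outside $\bigcup_{j=0}^Nf^{-j}(U)$. Suppose that, for each $i$, the points $f(z_i)$ and $z_{i+1}$ are equal or lie within $\eta$ of a common point of $P$. Then $z_n$ is a positive iterate of $z_0$ for some $g\in\mathcal U$.
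\end{lemma}

\begin{proof}
Measure $C^1$ distances through an isometric embedding of $M$ in a Euclidean space. Choose $\eps$ so that $\mathcal U$ contains the ball of radius $10\eps$ around $f$. Take $N$ and $C$ from Proposition~\ref{lin} with $m=d$.

For small $\eta$, the two ends of any jump lie in one box. If $z_i\in U$, the tower property and the assumption on $z_0$ show that $z_{i-N},\dots,z_{i-1},f(z_{i-1})$ is an orbit segment. Likewise, every term of the sequence lying in $\bigcup_{j=1}^Nf^{-j}(U)$ belongs to such a segment. We regard each visit $z_i\in U$ as a passage. Its source is $f(z_{i-1})$, its target is $z_i$, and its branch is given by that segment.

We treat the boxes $\Omega$ in turn, using the passages that remain. For a small $\theta>0$ put
\[
\tau_k=\theta\dist_o(y_k,\partial\Omega),\qquad \Delta(k,l)=C\,|\log_2(\tau_k/\tau_l)|,
\]
where $\dist_o$ refers to $|\cdot|_o$. Once $\theta$ is fixed, take $\eta$ so small that $|x_k-y_k|_o\le\tau_k$. Apply Lemma~\ref{select} to the relation $|y_k-y_l|_o\le\tau_k$. The survivors satisfy (a) and (b), so Proposition~\ref{lin} gives a further pruning and paths. By (ii), $|p_{k,a}-y_k|_o\le NK^NC\tau_k$.

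If $\Delta(k,l)>1$, then
\[
|y_k-y_l|_o\ge|\tau_k-\tau_l|/\theta\ge(1-2^{-1/C})\max(\tau_k,\tau_l)/\theta .
\]
So, for small $\theta$, \eqref{comp} holds for all pairs through $a$. Also $p_{k,a}$ lies in $\Omega$, at $|\cdot|_a$-distance at least $2C\tau_k/\eps$ from the boundary.

By Kirszbraun's theorem, $p_{k,a}\mapsto v_{k,a}$ extends to an $\eps$-Lipschitz map from $(V,|\cdot|_a)$ to $(V,|\cdot|_{a^-})$, of size $O(\theta)$ and with compact support in $\Omega$. Mollify it, and restore its values at the finitely many $p_{k,a}$ by small bumps. This gives a smooth $2\eps$-Lipschitz map $v_a$.

On the sheet $a$ over $\Omega$, replace $f$ by $\mathrm{id}+v_a$. These perturbations have disjoint supports. Each has $C^1$ size at most $8\eps+o(1)$ as $\theta\to0$, so the resulting map $g$ lies in $\mathcal U$. The $g$-orbit of $z_0$ follows the given sequence up to the first surviving passage $k$. It then follows the path of $k$ to the target of $\hat k$, resumes the sequence up to the next survivor, and so on. It ends at $z_n$.
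\end{proof}

\subsection{Towers}
From now on $f$ is non-degenerate. In particular it has countably many periodic points. The next lemma is a form of the small boundary property; compare \cite{Li}.

\begin{lemma}\label{cells}
Every open cover of an open set $W\subset M$ is refined by a family of disjoint open \emph{cells}, locally finite in $W$, with the following property. The set of points of $W$ outside the cells contains no periodic point and at most $d$ points of any orbit.
\end{lemma}

\begin{proof}
Choose smooth functions $\psi_i$ such that the sets $\{\psi_i>1\}$ cover $W$, and the compact sets $\{\psi_i\ge-1\}$ form a locally finite refinement of the cover. Embed $M$ in a Euclidean space. Add to the $\psi_i$ independent random polynomials of degree at most $d$, uniformly distributed in a small ball on which the sup norm over $M$ is less than $1$.

Polynomials of degree at most $d$ take arbitrary values at any $d+1$ distinct points. Fix indices $i_0,\dots,i_d$ and times $n_0,\dots,n_d$. Where the points $f^{n_s}(x)$ are distinct, the equations $\psi_{i_s}(f^{n_s}(x))=0$ therefore define a $C^1$ submanifold of codimension $d+1$ in the product of $M$ with the parameter space. Its projection to the parameter space has measure zero. So almost surely the zero sets together contain at most $d$ points of any orbit. Almost surely they contain no periodic point either. Take the cells $\{\psi_i>0\}\cap\bigcap_{j<i}\{\psi_j<0\}$.
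\end{proof}

\begin{lemma}\label{tower}
Let $N\ge1$ and let $X\subset M$ be finite. There are a tower $U$ of order $N$ with $\overline U\cap X=\emptyset$, an open set $U_0$ with $\overline{U_0}\subset U$, and a finite union $\Pi$ of periodic orbits, such that:
\begin{enumerate}[label=$\mathrm{(\roman*)}$]
\item every full orbit that avoids $U_0$ lies in $\Pi$;
\item every critical point has a positive iterate in $U_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the union of the periodic orbits that have period at most $N$ or meet $X$. It is finite and hyperbolic, and $f$ is a local diffeomorphism near it. Choose an open neighborhood $O$ of $\Pi$ containing no other full orbit, and $c>0$, such that $L=\log\dist(\cdot,\Pi)$ satisfies $|L\circ f-L|\le c$ on $O\setminus\Pi$. On $M\setminus\Pi$ put $\phi=\cos(L/(10cN))$. If $\Pi$ is empty, put $\phi=0$.

Apply Lemma~\ref{cells} to $M\setminus\Pi$. Take the cells so small that each is disjoint from its first $N$ preimages and $\phi$ varies by less than $1/10$ on it. Let $\tilde\phi$ be constant on each cell, with distinct values on distinct cells and $|\tilde\phi-\phi|<1/5$. Let $U_1$ be the set of points $x$ such that $x,\dots,f^{2N}(x)$ lie in cells and
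\[
\tilde\phi(f^N(x))<\tilde\phi(f^j(x))\qquad\text{for }0\le j\le2N,\ j\ne N.
\]
This set is open and disjoint from its first $N$ preimages. It meets every periodic orbit outside $\Pi$, as one sees by minimizing $\tilde\phi$ on the orbit.

By a \emph{tail} we mean a forward or backward half-orbit with pairwise distinct points. We claim that every tail visits $U_1$ infinitely often. It is enough to find one visit, and we may assume that the tail lies in the union of the cells. If it stays away from $\Pi$, it meets finitely many cells. The least value of $\tilde\phi$ that it takes infinitely often then gives a visit.

Otherwise, the tail contains segments in $O$ along which $L$ varies as much as we like. Indeed, start very close to $\Pi$ and move forward until the orbit leaves $O$ or the tail ends. If neither happens, wait until the orbit comes much closer to $\Pi$. Along these segments $\phi$ changes by at most $1/(10N)$ per iterate. So there is one with $\phi>0.9$ at both ends and $\phi<-0.9$ somewhere inside. The minimum of $\tilde\phi$ on it is attained more than $N$ iterates from the ends. This proves the claim.

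Remove from $U_1$ the set $X$ and the critical values of $f,\dots,f^N$. Apply Lemma~\ref{cells} to a cover of the remaining open set by boxes of order $N$, and let $U_2$ be the union of the new cells. By non-degeneracy, we have removed finitely many points from each tail and none from the periodic orbits outside $\Pi$. A full orbit is periodic or has a backward tail, so $U_2$ meets every full orbit not contained in $\Pi$. It also contains a positive iterate of each critical point.

The critical set is compact, and so is the set of full orbits with $x_0\notin O$. Hence some open $U_0$ with compact closure in $U_2$ satisfies (ii) and meets every full orbit that leaves $O$. This gives (i). Finally, take an open $U$ with $\overline{U_0}\subset U$ and $\overline U\subset U_2$. It meets finitely many cells, so it is a tower.
\end{proof}

\begin{lemma}\label{shadow}
For each $\eta>0$ there is $\delta>0$ such that every $\delta$-chain $x_0,\dots,x_n$ with $x_1,\dots,x_{n-1}\notin U_0$ is $\eta$-shadowed by an orbit segment.
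\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $\delta\to0$. Their lengths tend to infinity, and we may assume that $x_0\to z$. The positive iterates of $z$ avoid $U_0$, so by (ii) its orbit has no critical point. By (i) and compactness, there is $T$ such that, for small $\delta$, the points $x_T,\dots,x_{n-T}$ lie in a neighborhood of $\Pi$ where the hyperbolic shadowing lemma holds. This middle part is thus shadowed with an error tending to $0$. Extend the shadowing orbit $T$ iterates forward by $f$, and $T$ iterates backward by the local inverse of $f^T$ at $z$. The error still tends to $0$, a contradiction.
\end{proof}

\subsection{End of the proof}
Take $N$ from Lemma~\ref{box}. Apply Lemma~\ref{tower} with $X=\{f^j(x),f^j(y):0\le j\le N\}$, and take $\eta$ from Lemma~\ref{box} for $P=\overline{U_0}$. Reduce $\eta$ so that the $\eta$-balls around $x$ and $y$ lie in the given neighborhoods and miss $\bigcup_{j=0}^Nf^{-j}(U)$. Cut a fine chain from $x$ to $y$ at its visits to $U_0$, and shadow each piece by Lemma~\ref{shadow}. Lemma~\ref{box} applies to the concatenation of the shadowing segments.

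If $x=y$, regard the chain as cyclic. If arbitrarily fine cyclic chains through $x$ avoid $U_0$, then $x\in\Pi$ and we take $g=f$. Otherwise, cut the cyclic chain at its visits to $U_0$ only, and shadow the pieces. Open the result at the point $x'$ that shadows $x$. Lemma~\ref{box} then makes $x'$ periodic. \qed

\section{Proof of Proposition \ref{lin}}\label{s5}

\subsection{Shrinking an error by a definite factor}

\begin{lemma}\label{shrink}
Given $m,K,H\ge1$ and $\eps\in(0,1)$, there are $t$ and $\varrho$, and for each integer $\mu\ge1$ a number $R$, with the following property. Consider a tree of norms in dimension $m$, of depth at most $t$, with $|\cdot|_a\le H|\cdot|_{a^-}$ for all $a\neq o$. Consider a family of passages with \emph{centers} $c_k\in V$ such that
\[
|x_k-c_k|_o\le(\varrho+1)\tau_k .
\]
Assume that, for each $k$, the passages $l$ with $\Delta(k,l)\le R$ satisfy $\tau_l\le2\tau_k$, and at most $\mu$ of them satisfy $|c_l-c_k|_o\le10\varrho\tau_k$.

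Then there are a pruning with $\Delta(k,\hat k)\le R$ and paths such that survivors with $\Delta\le1$ are compatible at all common nodes. Moreover $|p_{k,a}-c_k|_o\le3\varrho\tau_k$ at all nodes, and
\[
|p_{k,a}-c_k|_o\le\varrho\tau_k\qquad\text{at depth }t.
\]
\end{lemma}

\begin{proof}
Put $G=3\cdot2^m$ and $G'=2mG+2$. Let $A\ge24$ be the constant, depending only on $m$, found in Step~2. Put $\lambda=\eps/(2AK)$ and choose $t$ with $\lambda(1+\lambda)^{t-1}\ge2G'$. Set
\[
s_j=(11mH)^j,\qquad L=11mK^ts_t+G',\qquad\varrho=2L^2/\lambda,\qquad R=(5\mu)^{G+2}.
\]
In orthonormal coordinates, for $s\in2^{\mathbb Z}$ and $q\in\mathbb Z^m$, let
\[
\chi_{s,q}(p)=\prod_{i=1}^m\bigl(1-|p_i/s-q_i|\bigr)_+,\qquad Q(s,q)=\{\chi_{s,q}>0\}.
\]
For each $s$, these functions form a partition of unity and are $(m/s)$-Lipschitz. The \emph{type} of the cube $Q(s,q)$ is $(\log_2s\bmod3,\ q\bmod2)$. Number the types from $1$ to $G$. Distinct cubes of the same type and size are disjoint.

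\smallskip
\noindent\emph{Step 1: pruning.} We use the norm $|\cdot|_o$ and make $G+1$ rounds. Put $h_i=(5\mu)^{G+2-i}$. In round $i$, as long as possible, we let some $k$ absorb some $l>k$ with $\Delta(k,l)\le h_i$, subject to the following rule on their current targets.
\begin{itemize}
\item For $i\le G$, both lie in one cube $Q(s,q)$ of type $i$ with $\tau_k/8<s\le\tau_k$.
\item For $i=G+1$, the target of $l$ is strictly closer to $c_k$ than the target of $k$.
\end{itemize}
During a round $i\le G$, the successive targets of $k$ stay in one cube, of diameter at most $2m\tau_k$. So, writing $x_k$ from now on for the current target, we always have
\begin{equation}\label{loss}
|x_k-c_k|_o\le(\varrho+G'-1)\tau_k\le2\varrho\tau_k .
\end{equation}

A given target has at most $\mu$ owners during round $i$. Indeed, its first $\mu+1$ owners would be within $\Delta$-distance $\mu h_i\le R$ of one another, and by \eqref{loss} their centers would violate the hypothesis. So a target travels a $\Delta$-distance at most $\mu h_i$ in round $i$. It travels at most $h_i/4$ after round $i$, and at most $R$ in total.

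For survivors $k<l$ we now have
\begin{align}
|x_l-c_k|_o&\ge|x_k-c_k|_o&&\text{if }\Delta(k,l)\le\mu,\label{minimal}\\
|x_l-x_k|_o&\ge\tau_k/8&&\text{if }\Delta(k,l)\le1.\label{sep}
\end{align}
The first inequality comes from the last round. If the second failed, both targets would lie in a cube $Q(s,q)$ with $\tau_k/4<s\le\tau_k/2$, say of type $i$. At the end of round $i$, their owners were at distance at most $1+h_i/2\le h_i$, and the earlier one had scale in $[\tau_k/2,2\tau_k]$. So another absorption was possible, a contradiction.

\smallskip
\noindent\emph{Step 2: the paths.} Let $n_k$ be the $|\cdot|_o$-unit vector pointing from $x_k$ to $c_k$, arbitrary if these points agree. At depth $1$ put $p_{k,a}=x_k+\lambda\tau_kn_k$. We maintain the bound $|p_{k,b}-x_k|_b\le s_j\tau_k$ at depth $j$.

Let $b$ have depth $j$, with $1\le j<t$. Consider the passages through $b$, write $p_k=p_{k,b}$, and use cubes for $|\cdot|_b$. For each cube $Q(s,q)$, divide the passages with $p_k\in Q(s,q)$ into the classes of the equivalence relation generated, among them, by $\Delta\le1$. Such a class, together with its cube, is a \emph{cluster} if one of its members $k$ satisfies $s_j\tau_k\le s<2s_j\tau_k$.

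A cluster has at most $\mu$ members. Otherwise $\mu+1$ of them would be within $\Delta$-distance $\mu$ of that member $k$. Their targets would be within $L\tau_k$ of $x_k$, and their centers within $10\varrho\tau_k$ of $c_k$, in the norm $|\cdot|_o$. Hence any two members $k,l$ of a cluster satisfy
\begin{equation}\label{cluster}
\begin{gathered}
\Delta(k,l)\le\mu,\qquad s_j\tau_k/2\le s<4s_j\tau_k,\\
|x_l-p_k|_b\le10ms_j\tau_k,\qquad|x_l-x_k|_o\le L\tau_k .
\end{gathered}
\end{equation}

For a cluster $\Gamma$ with cube $Q(s,q)$, put $\chi_\Gamma(k)=\chi_{s,q}(p_k)$ if $k\in\Gamma$, and $\chi_\Gamma(k)=0$ otherwise. Each $k$ belongs to at most $G$ clusters, and $\sum_\Gamma\chi_\Gamma(k)\ge1$. Define
\[
u_k=\frac{\sum_\Gamma\chi_\Gamma(k)\,x_{\max\Gamma}}{\sum_\Gamma\chi_\Gamma(k)},\qquad p_{k,a}=p_k+\lambda(p_k-u_k),
\]
where $a$ is the next node on the branch of $k$, if there is one. By \eqref{cluster}, $|p_{k,a}-x_k|_a\le s_{j+1}\tau_k$.

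Suppose that $\Delta(k,l)\le1$. If a cluster contains only one of $k,l$, then its cube misses the point of the other. So $|\chi_\Gamma(k)-\chi_\Gamma(l)|\le m|p_k-p_l|_b/s$ for every cluster. The two vectors of normalized weights thus differ, in the $\ell^1$ norm, by at most $16mG\,|p_k-p_l|_b/(s_j\tau_k)$. When $|p_k-p_l|_b\le s_j\tau_k$, all the averaged points lie within $21ms_j\tau_k$ of $p_k$. In that case we obtain
\[
|(p_k-u_k)-(p_l-u_l)|_b\le A\,|p_k-p_l|_b ,
\]
with $A$ depending only on $m$. When $|p_k-p_l|_b>s_j\tau_k$, the same bound follows directly from \eqref{cluster}.

At a common child $a$ of $b$ we therefore have $|v_{k,a}-v_{l,a}|_b\le\lambda A|p_{k,b}-p_{l,b}|_b$. By \eqref{sep}, this also holds for $b=o$. Since $\lambda A\le1/2$,
\[
|v_{k,a}-v_{l,a}|_b\le2\lambda A\,|p_{k,a}-p_{l,a}|_b\le\eps\,|p_{k,a}-p_{l,a}|_a .
\]

\smallskip
\noindent\emph{Step 3: the gain.} Here all norms and inner products are those of the root. We have $|p_{k,a}-x_k|\le L\tau_k\le\varrho\tau_k/2$. With \eqref{loss}, this gives the bound at all nodes. It also gives the bound at depth $t$ when $\rho:=|x_k-c_k|\le\varrho\tau_k/2$. So assume $\rho>\varrho\tau_k/2$.

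Let $l=\max\Gamma$ for a cluster containing $k$. Then $l\ge k$, so \eqref{minimal} and \eqref{cluster} give
\[
\langle n_k,x_l-x_k\rangle\le\frac{|x_l-x_k|^2}{2\rho}\le\frac{\lambda\tau_k}2 .
\]
Hence $\langle n_k,u_k-x_k\rangle\le\lambda\tau_k/2$. Let $\delta_j=\langle n_k,p_{k,a}-x_k\rangle$, where $a$ has depth $j$. Then $\delta_1=\lambda\tau_k$ and
\[
\delta_{j+1}-\lambda\tau_k/2\ge(1+\lambda)(\delta_j-\lambda\tau_k/2).
\]
So $\delta_t\ge G'\tau_k$. At depth $t$, by \eqref{loss},
\[
|p_{k,a}-c_k|\le\rho-\delta_t+\frac{|p_{k,a}-x_k|^2}{2\rho}\le(\varrho-1+\lambda/2)\tau_k\le\varrho\tau_k .\qedhere
\]
\end{proof}

\subsection{Choosing the scales}

\begin{lemma}\label{weights}
Given $m\ge0$, $L\ge1$ and $\eta\in(0,1)$, there are $n$ and $C_*$ with the following property. Let $\|\cdot\|_0,\dots,\|\cdot\|_{n-1}$ be Euclidean norms on an $m$-dimensional space, consecutive ones being within a factor $L$. One can choose $r_j\in(0,C_*]$, with $r_0=1$ and with $r_j$ depending only on $\|\cdot\|_0,\dots,\|\cdot\|_j$, so that
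\[
r_i\|\xi\|_i\le\eta\sum_{j<n}r_j\|\xi\|_j\qquad\text{for all }\xi\text{ and all }i<n .
\]
\end{lemma}

\begin{proof}
The case $m=0$ is trivial. Let $n'$ and $C'_*$ work in dimension $m-1$, and put $\kappa=\eta/((n'+1)C_*'L^{n'})$. After setting $r_0=1$, we choose the weights in rounds of length $n'$.

Suppose that a round starts at time $i$, and let $\Sigma=\sum_{j<i}r_j\|\cdot\|_j$. Let $\zeta$ maximize $\Sigma$ on the unit sphere of $\|\cdot\|_i$, and put $\sigma=\Sigma(\zeta)$. A supporting functional of $\Sigma$ at $\zeta$ also supports $\sigma\|\cdot\|_i$ there. Hence $\sigma|\langle\zeta,\xi\rangle_i|\le\Sigma(\xi)$ for all $\xi$.

During the round, use the rule for dimension $m-1$ on the $\|\cdot\|_i$-orthogonal complement of $\zeta$, and multiply its weights by $\kappa\sigma$. Replacing $\xi$ by its projection to this complement changes each new term $r_j\|\xi\|_j$ by at most $\kappa C_*'L^{n'}\Sigma(\xi)$. So each new term is at most
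\[
\eta\sum_{i\le j<i+n'}r_j\|\xi\|_j+\eta\,\Sigma(\xi),
\]
as required. Also $r_i\|\cdot\|_i=\kappa\sigma\|\cdot\|_i\ge\kappa\Sigma$, so each round multiplies $\Sigma$ by at least $1+\kappa$. After $\lceil1/(\kappa\eta)\rceil$ rounds the required inequality holds for the term $r_0\|\cdot\|_0$ as well. The weights are bounded in terms of $m,L,\eta$, by induction on the rounds.
\end{proof}

\subsection{The induction on the dimension}
Proposition~\ref{lin} is trivial for $m=0$. Let $N'$ and $C'$ work for $m-1$, with the same $K$ and $\eps$. Below, a \emph{constant} depends only on $m,K,\eps$. Put
\begin{gather*}
C_1=N'K^{N'}C',\qquad J=4K^{N'}C_1/\eps,\qquad W=2C'J,\\
\mu_0=\lceil(16C_1+1)^m\rceil,\qquad A_0=6K/\eps,\qquad\eta_0=A_0^{-2\mu_0},\qquad H=12W/\eta_0 .
\end{gather*}
Take $t$ and $\varrho$ from Lemma~\ref{shrink}. Choose $\eta$ with $24\varrho KW\sqrt{m\eta}\le\eta_0$. Take $n$ and $C_*$ from Lemma~\ref{weights}, with $L=(KH)^t$. Set
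\[
N=nt+1+N',\qquad C_2=H^{nt}(6+36\varrho nC_*).
\]

\subsubsection*{Stopping nodes}
Follow a branch from the root. If $|\cdot|_a\le H|\cdot|_{a^-}$ fails at some node of depth at most $nt$, the first such node is a \emph{singular stopping node}. Otherwise the node of depth $nt+1$ is a \emph{regular stopping node}.

Write $o_j$ for the node of depth $jt$ on the branch. If $j<n$ and $o_j$ is strictly above the stopping node, let $r_j$ be the weight given by Lemma~\ref{weights} for the duals of $|\cdot|_{o_0},\dots,|\cdot|_{o_j}$. It depends only on the node $o_j$.

To each stopping node $a$ we attach a number $\Lambda_a>0$, bounded by a constant, and a vector $w_a$ with $|w_a|_a=W\Lambda_a$. If $a$ is singular, we take $\Lambda_a=2C_2/\eta_0$ and choose $w_a$ with $|w_a|_{a^-}\le|w_a|_a/H$. If $a$ is regular, we put
\[
S_a=\sum_{j<n}r_jB_{o_j},\qquad\sigma_a=\max_{w\in S_a}|w|_{a^-},\qquad\Lambda_a=\frac{\sigma_a}{KW},
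\]
and choose $w_a\in S_a$. This is possible because $|\cdot|_a\ge|\cdot|_{a^-}/K$.

In the regular case, let $\gamma_j$ be the maximum of $|\cdot|_{a^-}$ on $r_jB_{o_j}$. The sum in Lemma~\ref{weights} is the support function of $S_a$, so $\gamma_j\le\eta\sigma_a$. Evaluating that sum on a dual orthonormal basis for $|\cdot|_{a^-}$ gives $\sum_j\gamma_j\le m\sigma_a$. Hence
\begin{equation}\label{square}
\sum_{j<n}\gamma_j^2\le m\eta\,\sigma_a^2 .
\end{equation}

\subsubsection*{Conventions}
We build the paths in $n+3$ stages. Within a stage we treat the relevant nodes one at a time. Pruning at one of them only deletes passages through the others.

Each absorption of $l$ by $k$ takes place at a common node $b$. The passage $k$ takes over the points of $l$ already defined at $b$ and above. It keeps its branch, scale and source, and its own points below $b$.

A constant $\mu$ will be specified in Stages $3,\dots,n+2$. It does not depend on the choices we make now. Let $R_0$ be the largest of $C'$, $\mu_0$ and the number $R$ that Lemma~\ref{shrink} assigns to $\mu$. Put $h_i=(5R_0)^{n+3-i}$ and take $C\ge5R_0h_1$. During Stage $i$, points will change owner over a $\Delta$-distance at most $R_0h_i$. So they travel at most $h_i/4$ after Stage $i$, and at most $C$ in total. Compatibility obtained in a stage $i\le n+2$ for $\Delta\le h_i$ therefore holds at the end for $\Delta\le1$. By (b), all scales compared below are within a factor $2$.

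\subsubsection*{Stage 1: separating the sources}
For each stopping node $a$, apply Lemma~\ref{select} to the passages through $a$ and the relation
\begin{equation}\label{tile}
\Delta(k,l)\le h_1\quad\text{and}\quad y_l-y_k\in\tau_k\bigl(\Lambda_aB_a+[-1,1]w_a\bigr).
\end{equation}
For a survivor $k$, write $y_k^*$ for the source of the original owner of its target.

\subsubsection*{Stage 2: removing the errors modulo $w_a$}
Fix a stopping node $a$. The subtree rooted at $a$, with the quotient norms, is a tree of norms on $V/\mathbb Rw_a$. Give each passage through $a$ the scale $\Lambda_a\tau_k$, and take the classes of $y_k$ and $y_k^*$ as its source and target. Let $\Delta'$ be the distance in the graph that joins $k$ and $l$ when
\[
\Delta(k,l)\le h_2\quad\text{and}\quad|y_k-y_l|_a\le J\Lambda_a\max(\tau_k,\tau_l).
\]

Hypothesis (a) holds by \eqref{tile}. Suppose that $k<l$ and $\Delta'(k,l)\le C'$. Then $\Delta(k,l)\le h_1$ and $|y_k-y_l|_a\le W\Lambda_a\tau_k$. The pair does not satisfy \eqref{tile}, so the component of $y_l-y_k$ orthogonal to $w_a$ is longer than $\Lambda_a\tau_k$. This is (b). The induction hypothesis now gives a pruning and paths in the quotient.

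At each node $b$ below $a$, lift the steps to the $|\cdot|_{b^-}$-orthogonal complement of $w_a$. Adding the lifted steps to $y_k$, from the bottom up, defines $p_{k,b}$ at $a$ and below, with
\begin{equation}\label{lift}
|p_{k,b}-y_k|_b\le C_1\Lambda_a\tau_k .
\end{equation}
Passages with $\Delta\le h_2$ are compatible below $a$. If they are joined in the graph, this holds because the lift is isometric and the projection does not increase norms. If they are not joined, put $\tau=\max(\tau_k,\tau_l)$. Only the $N'$ levels below $a$ have nonzero steps, and there
\[
\eps\,|p_{k,b}-p_{l,b}|_b\ge\eps(K^{-N'}J-2C_1)\Lambda_a\tau\ge2C'\Lambda_a\tau\ge|v_{k,b}-v_{l,b}|_{b^-}.
\]

Put $z_k=p_{k,a}$. Let $k'$ own the target of $k$ at the start of this stage, and let $l$ be its original owner. Then $y_l-z_k$ is a multiple of $w_a$. Write it as
\[
(y_l-y_{k'})+(y_{k'}-y_k)+(y_k-z_k).
\]
By \eqref{tile}, the bound $\Delta'(k,k')\le C'$ and \eqref{lift}, its $|\cdot|_a$-norm is at most $6W\Lambda_a\tau_k$. With (a), we obtain
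\begin{equation}\label{rest}
p_{k,o}-z_k\in6\tau_k\bigl(B_o+[-1,1]w_a\bigr).
\end{equation}

\subsubsection*{Stages $3,\dots,n+2$: reducing the errors along $w_a$}
For $j=0,\dots,n-1$ in turn, we apply Lemma~\ref{shrink} at every node $o_j$ strictly above the stopping nodes. We use the next $t$ levels, cutting each branch just above its stopping node. The targets are $p_{k,o_j}$, the scales are $\tau_k'=12r_j\tau_k$, and the pseudo-metric is $\Delta/h_{j+3}$. We shall choose the centers so that in the end
\begin{equation}\label{small}
|p_{k,a^-}-z_k|_{a^-}\le\eta_0\Lambda_a\tau_k ,
\end{equation}
where $a$ is the stopping node of $k$.

If $a$ is singular, take $c_k=p_{k,o_j}$. The deepest point defined for $k$ above $a$ then moves by at most $36\varrho r_j\tau_k$, in the norm $|\cdot|_{o_j}$, in Stage $j+3$. By \eqref{rest}, the left side of \eqref{small} is at most $(C_2+6W\Lambda_a/H)\tau_k=\eta_0\Lambda_a\tau_k$.

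If $a$ is regular, then \eqref{rest} shows that $p_{k,o}-z_k\in12\tau_kS_a$. Write this vector as $\sum_{i<n}b_{k,i}$, with $|b_{k,i}|_{o_i}\le12r_i\tau_k$. We maintain, before Stage $j+3$,
\[
p_{k,o_j}-z_k=e_k+\sum_{i\ge j}b_{k,i},\qquad|e_k|_{a^-}^2\le(24\varrho\tau_k)^2\sum_{i<j}\gamma_i^2 .
\]
As in Blackwell's approachability argument \cite{Bl}, we make each new error form a non-acute angle with the accumulated one. Let $\nu\in B_{o_j}$ maximize $\langle e_k,\cdot\rangle_{a^-}$, and take
\[
c_k=p_{k,o_j}-b_{k,j}-\varrho\tau_k'\nu .
\]
This center is within $(\varrho+1)\tau'_k$ of the target. Lemma~\ref{shrink} gives $p_{k,o_{j+1}}=c_k+\varrho\tau_k'\nu'$ with $\nu'\in B_{o_j}$. So $e_k$ increases by $\varrho\tau_k'(\nu'-\nu)$. For $|\cdot|_{a^-}$, this vector has nonpositive inner product with $e_k$ and norm at most $24\varrho\tau_k\gamma_j$. The bound on $e_k$ is thus preserved. For $j=n$, it gives \eqref{small} by \eqref{square} and the choice of $\eta$.

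It remains to specify $\mu$. In both cases the estimates above, with \eqref{lift} and \eqref{rest}, bound $|c_k-y_k|_o/\tau_k$ by a constant independent of the $h_i$. So the passages counted in the hypothesis of Lemma~\ref{shrink} have sources within $C_3\tau_k$ of $y_k$, in the norm $|\cdot|_o$, for another such constant $C_3$. They are pairwise at $\Delta$-distance at most $C$, so by (b) their sources are $\tau_k/2$-separated. We may therefore take $\mu=\lceil(4C_3+1)^m\rceil$.

\subsubsection*{Stage $n+3$: the stopping nodes}
The paths are now complete, and compatibility is missing only at the stopping nodes. We obtain it by cuts of the kind used in \cite{Ha,BC}. Fix a stopping node $a$ and write $v_k=v_{k,a}$. As long as two passages $k<l$ with $\Delta(k,l)\le1$ are incompatible at $a$, let $k$ absorb $l$ at $a^-$. For such a pair,
\begin{equation}\label{merge}
|z_l-z_k|_a<(|v_k|_{a^-}+|v_l|_{a^-})/\eps ,
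\end{equation}
and the new step of $k$ is $v_l+z_l-z_k$.

Give each passage a \emph{group}, initially consisting of itself, and unite the groups of $k$ and $l$ when $k$ absorbs $l$. We claim that the size $s$ of the group of $k$ is at most $\mu_0$, and that all its members $i$ satisfy
\[
\Delta(k,i)\le s-1,\qquad\max\bigl(|v_k|_{a^-},\,|z_i-z_k|_a\bigr)\le A_0^s\eta_0\Lambda_a\tau_k .
\]
Initially this is \eqref{small}. By \eqref{merge} and the value of $A_0$, the displayed inequalities survive an absorption, with a new size $s\le2\mu_0$. Then $A_0^s\eta_0\le1$. By \eqref{lift}, the sources of the members lie within $4C_1\Lambda_a\tau_k$ of $y_k$, in the norm $|\cdot|_a$. They are $\Lambda_a\tau_k/2$-separated by Stage~1, since $h_1\ge4\mu_0$. So $s\le\mu_0$, which proves the claim.

When the process stops, (iii) holds. Property (i) was obtained in Stage~2. In every stage the steps $|v_{k,b}|_{b^-}$ were bounded by a constant times the scale of their owner, so (ii) holds after enlarging $C$. This proves Proposition~\ref{lin}, and with it Theorems~\ref{A}, \ref{B} and~\ref{C}. \qed

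\end{document}
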